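\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\ft}{\mathfrak t}
\newcommand{\be}{\mathbf e}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title[Soliton resolution for the vector GP equation]
{Soliton resolution in the energy space for the one dimensional
vector Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

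\begin{document}

\begin{abstract}
We prove soliton resolution for every finite-energy solution of the one
dimensional Gross-Pitaevskii system with $N$ components (the defocusing
Manakov system on a nonzero background). No smallness, weighted decay or
spectral genericity is assumed. The solution splits into at most countably
many bound states of dark and dark-bright solitons, and a remainder which
tends uniformly locally to the constants of modulus one. Each eigenvalue
produces exactly as many solitons as its multiplicity.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the system of coupled Gross-Pitaevskii equations
\begin{equation}\label{GP}
iq_t+q_{xx}=2(|q|^2-1)q,\qquad q:\R\times\R\to\C^N,\quad N\ge2,
\end{equation}
with $|q|\to1$ at spatial infinity. We regard $q$ as a row vector. The system
describes mixtures of Bose-Einstein condensates and polarized light in
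defocusing media. It is invariant under $q\mapsto qU$, $U\in U(N)$, and it is
globally well-posed (see Subsection \ref{ss:flow}) in the energy space
\[
X=\Big\{q\in H^1_{\rm loc}(\R;\C^N):\
\cE(q)=\int_\R|q_x|^2+(|q|^2-1)^2\,dx<\infty\Big\}.
\]
Elements of $X$ need not have limits at infinity.

For $\zeta=\xi+i\nu$ in the half disc $\Omega=\{\Im\zeta>0,\ |\zeta|\le1\}$ let
\begin{equation}\label{soliton}
Q_\zeta(x)=\frac1{|\zeta|}\Big(\nu\tanh(\nu x)-i\xi,\ \
\nu\sqrt{1-|\zeta|^2}\,e^{-i\xi x}\sech(\nu x),\ 0,\dots,0\Big).
\end{equation}
Then $Q_\zeta(x+2\xi t)\diag(1,e^{i|\zeta|^2t},1,\dots,1)$ solves \eqref{GP}, and
$1-|Q_\zeta|^2=\nu^2\sech^2(\nu x)$. For $|\zeta|=1$ these are the dark solitons
of the scalar equation. For $|\zeta|<1$ they are the dark-bright solitons
\cite{BA}. Many of them share each velocity, and they can form oscillating
bound states. The soliton resolution conjecture predicts that nothing else
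survives as $|t|\to\infty$.

For the scalar equation, which was integrated in \cite{ZS}, Koch and Liao
\cite{KL1,KL2} defined the transmission coefficient on the whole energy space,
and below it, and obtained global bounds from it. Single solitons are
asymptotically stable in the energy space \cite{BGS,GS}. For localized data,
resolution inside the sound cone is due to Cuccagna and Jenkins \cite{CJ}; see
Holmer and Zhang \cite{HZ} for recent global asymptotics near a soliton and
for further references.

The vector system is also integrable \cite{Ma}. Its scattering theory on a
nonzero background was developed in \cite{PAB,BK}. The results closest to ours
are those of Geng, Zhang and Wei \cite{GZW} and of Zhang, Geng, Li and Liu
\cite{ZGLL}. They find asymptotics for $N=2$ in the soliton and Painlev\'e
regions by Riemann-Hilbert methods, which need data converging fast to constant
vectors. In the energy space, orbital stability of dark solitons under
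two-component perturbations is proved in \cite{KMM}. For the Benjamin-Ono
equation soliton resolution was obtained in \cite{GGM} from an explicit formula
for the solution.

Here we prove soliton resolution for \eqref{GP} for all $N$ and all data in $X$,
on the whole line. Subsection \ref{ss:multi} describes the asymptotic states,
Subsection \ref{ss:main} contains the main results, and Subsection
\ref{ss:ideas} explains the method.

\subsection{Eigenvalues and multi-solitons}\label{ss:multi}
Let $J=\diag(1,-1,\dots,-1)$ and $Y^\dagger=JY^*J$. We write vectors in
$\C^{1+N}$ as $u=(u_1,u_\perp)$, and $\C_+$ is the upper half plane. For bounded
continuous $p:\R\to\C^N$ the Lax equation is
\begin{equation}\label{Lax}
u_x=Au,\qquad A=-i\lambda J+\mathbf p,\qquad
\mathbf p=\begin{pmatrix}0&p\\p^*&0\end{pmatrix}.
\end{equation}
We use the parameters
\[
\lambda=\tfrac12(\zeta+\zeta^{-1}),\qquad z=\tfrac12(\zeta-\zeta^{-1}).
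\]
If $\zeta\in\C_+$ and $|\zeta|>1$, then $\Im\lambda>0$. The solutions which are
square integrable at $-\infty$ then form a line, and those which are square
integrable at $+\infty$ form a hyperplane. Let $\Pi^p(x;\zeta)$ be the projection
onto the line along the hyperplane, both evaluated at $x$.

For $p\in X$ this projection continues meromorphically to $\zeta\in\C_+$ (Lemma
\ref{lem:cont}). Its poles lie in $\Omega$ and do not depend on $x$. We call them
the \emph{eigenvalues} of $p$, and their orders the \emph{multiplicities}. They
are the zeros of the transmission coefficient, and they are conserved by the
flow. We allow infinitely many of them.

\begin{defi}\label{def:R}
Let $\Lambda\subset\Omega$ lie on a vertical line, with
$\sum_{\zeta\in\Lambda}\Im\zeta<\infty$, and let $B_\Lambda$ be its Blaschke
product in $\C_+$. A bounded continuous $p$ belongs to $\cR(\Lambda)$ if for each
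$x$ the function $\Pi=\Pi^p(x;\cdot)$ continues meromorphically to the Riemann
sphere, minus the accumulation point of $\Lambda$ if there is one, satisfies
\begin{equation}\label{refl}
\Pi(\bar\zeta)=\Pi(\zeta)^\dagger,\qquad \Pi(1/\zeta)\Pi(\zeta)=0,
\end{equation}
and if
\begin{equation}\label{F}
F(\zeta):=\frac{\zeta^2-1}{(\zeta+i)^2}\,B_\Lambda(\zeta)\,\Pi(\zeta)
\quad\text{is bounded in }\C_+.
\end{equation}
\end{defi}

For finite $\Lambda$ the function $\Pi$ is rational with simple poles. So $p$ is
a reflectionless potential with finitely many simple eigenvalues, that is, a
multi-soliton, and all its constituents have the same velocity. We compare
potentials by a uniform analogue of the distance of \cite{KL1},
\[
d(p,\tilde p)=\sup_{y\in\R}\ \inf_{U\in U(N)}\ \sup_{|x-y|\le1}|p(x)-\tilde p(x)U|.
\]

\begin{thm}[Multi-solitons]\label{thm:R}
Let $p\in\cR(\Lambda)$.
\begin{enumerate}
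\item If $\Pi^p$ has no pole in $\C_+$, then $p$ is a constant of modulus one.
Otherwise $|p|<1$ everywhere.
\item If $\zeta$ is the only pole in $\C_+$, then $p=Q_\zeta(\cdot-x_0)U$ for some
$x_0\in\R$, $U\in U(N)$.
\item If $\Lambda$ is finite, then finitely many Darboux transformations
\eqref{Darboux} reduce $p$ to a constant or a dark soliton.
\item If $\Lambda=\{\zeta_1,\zeta_2,\dots\}$ is infinite, there are
$p_m\in\cR(\{\zeta_1,\dots,\zeta_m\})$ with $d(p,p_m)\to0$.
\end{enumerate}
\end{thm}

\subsection{Soliton resolution}\label{ss:main}
From now on $q$ is a solution of \eqref{GP} with $q(0)\in X$, and $Z$ is its set
of eigenvalues. For $v\in[-\infty,\infty]$ let $Z_v=\{\zeta\in Z:-2\Re\zeta=v\}$.
This set is empty if $|v|\ge2$, and we shall see that
$\sum_{\zeta\in Z_v}\Im\zeta<\infty$.

\begin{thm}[Local limits]\label{thm:limit}
Let $|t_n|\to\infty$ and $x_n/t_n\to v\in[-\infty,\infty]$. If
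$q(t_n,x_n+\cdot)\to p$ locally uniformly, then $p\in\cR(Z_v)$.
\end{thm}

\begin{thm}[Soliton resolution]\label{thm:main}
Every sequence of times with $|t_n|\to\infty$ has a subsequence for which there
is an at most countable, possibly empty, family of velocities $v_j\in(-2,2)$,
nonconstant states $p^j\in\cR(Z_{v_j})\cap X$ and positions $x_n^j$ with the
following properties.
\begin{enumerate}
\item $x_n^j/t_n\to v_j$, $|x_n^j-x_n^l|\to\infty$ for $j\ne l$, and
$q(t_n,x_n^j+\cdot)\to p^j$ locally uniformly.
\item For every $\varepsilon>0$ there are $m,R$ such that for large $n$
\[
\inf_{|\omega|=1}\ \sup_{|x-y|\le1}|q(t_n,x)-\omega|<\varepsilon
\quad\text{whenever }|y-x_n^j|\ge R\text{ for all }j\le m.
\]
In particular
\[
\lim_{m\to\infty}\limsup_{n\to\infty}\Big\||q(t_n)|^2-1-
\sum_{j\le m}\big(|p^j(\cdot-x_n^j)|^2-1\big)\Big\|_{L^\infty(\R)}=0.
\]
\item An eigenvalue of $q$ of multiplicity $k$ is an eigenvalue of exactly $k$
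of the $p^j$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
\emph{(a)} $\||q(t)|-1\|_{L^\infty}\to0$ as $|t|\to\infty$ if and only if
$Z=\emptyset$.

\emph{(b)} Suppose that distinct eigenvalues have distinct real parts, and list
them with multiplicity as $\zeta_j=\xi_j+i\nu_j$. There are mutually diverging
positions $x_j(t)=-2\xi_jt+o(t)$ and matrices $U_j(t)\in U(N)$ such that
$q(t,x_j(t)+\cdot)U_j(t)\to Q_{\zeta_j}$ locally uniformly, and for every $m$
\[
\limsup_{|t|\to\infty}\Big\|1-|q(t)|^2-\sum_{j\le m}\nu_j^2
\sech^2\big(\nu_j(\cdot-x_j(t))\big)\Big\|_{L^\infty(\R)}\le\sup_{j>m}\nu_j^2 .
\]
The right hand side tends to zero as $m\to\infty$.
\end{cor}

\begin{rmk}
We give no rate of convergence, and we do not describe the radiation in the
energy norm.
\end{rmk}

\subsection{Ideas of the proofs}\label{ss:ideas}
\subsubsection{Ideas of the proof of Theorem \ref{thm:limit}}
We use no inverse scattering. The transfer matrix from $(0,0)$ to $(t,x)$ has
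three modes. A monotone quadratic form shows that each mode evolves by a scalar
multiplier, up to a matrix which is controlled uniformly in $(t,x)$ by one
bounded holomorphic function $S$.

Near almost every point of $\R\setminus[-1,1]$ the multipliers are ordered by
size, as in the sign charts of Deift and Zhou \cite{DZ}. Weak limits in a Hardy
space then show that $p$ is reflectionless. This is a space-time version of the
theorems of Breimesser and Pearson \cite{BP} and Remling \cite{Re} on limits of
spatial shifts. It needs a Szeg\H{o} condition of the type found by Deift and
Killip \cite{DK}.

For the vector system this is not enough. Self-adjointness does not control the
eigenvalues inside $\Omega$. They may be multiple and may accumulate on $[-1,1]$,
and $S$ may have a singular inner factor. Thus $\Pi^p$ could have essential
singularities, as happens for the rogue waves of infinite order \cite{BLM}. We
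exclude them by differentiating the transfer matrix in $\lambda$, a device
familiar from isomonodromic deformations. After a correction which depends only
on the initial data, the logarithmic derivative divided by $|t|+|x|$ converges
to a multiple of the projection. It has only simple poles and no exponential
growth at the boundary, and both properties pass to the limit. The argument
also covers the velocities $0$ and $\pm2$, which correspond to $\lambda=\infty$
and to the branch points.

\subsubsection{Proof of Corollary \ref{cor} from Theorems \ref{thm:R} and
\ref{thm:main}}
Part (a) follows from (2), (3) and Theorem \ref{thm:R}(1). In part (b) each $p^j$
is a soliton, and we may take $x_n^j$ to be its center. Let $\varrho$ be a metric
for locally uniform convergence. For $\zeta\in Z$ of multiplicity $k$, Theorem
\ref{thm:main} shows that the infimum over $y\in\R^k$ of
\[
\sum_j\Big(\inf_U\varrho\big(q(t,y_j+\cdot)U,Q_\zeta\big)
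+|y_j/t+2\Re\zeta|\Big)+\sum_{j\ne l}|y_j-y_l|^{-1}
\]
tends to zero. We take almost minimizers as the $k$ positions belonging to
$\zeta$. Along any subsequence as in Theorem \ref{thm:main} they agree, by (1) and
(2), with the $k$ centers from (3), up to a permutation and an error $o(1)$. The
estimate follows from (2). Finally $\nu_j\to0$ if $Z$ is infinite, because
$Z\subset\Omega$ is discrete in $\C_+$. \qed

\subsection*{Organisation of the paper}
Section \ref{sec:T} contains the estimates for the transfer matrix. Theorem
\ref{thm:limit} is proved in Section \ref{sec:limit}, and Theorems \ref{thm:R}
and \ref{thm:main} in Section \ref{sec:res}. We use the basic theory of Hardy and
Smirnov classes \cite{Du} without further comment.

\section{The transfer matrix}\label{sec:T}
In this section we decompose the transfer matrix into three modes and estimate
them. Constants may depend on the solution, but not on $(t,x)$. We put
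$\tau=1+|t|+|x|$. A superscript $0$ denotes evaluation at $(t,x)=(0,0)$.

\subsection{The flow and the Lax pair}\label{ss:flow}
A function in $X$ is bounded in terms of its energy, and its modulus tends to
$1$ at infinity. Let $r$ be a mollification of $q(0)$. The equation for $b=q-r$ is
\[
ib_t+b_{xx}=2(|r+b|^2-1)(r+b)-r''.
\]
Its right hand side is locally Lipschitz on $H^k$, $k\ge1$. The usual
contraction argument gives a unique local solution in $H^1$, continuous
dependence, persistence of regularity and conservation of $\cE$. The energy
bounds $b_x$ and the right hand side in $L^2$, so the solution is global. The
translates $q(t,x+\cdot)$ are precompact for locally uniform convergence, and
their limits lie in $X$.

Equation \eqref{GP} is the compatibility condition for
\[
T_x=AT,\qquad T_t=\big(2\lambda A+iJ(\mathbf q_x-\mathbf q^2+1)\big)T,\qquad
T(0,0;\lambda)=1 .
\]
This defines $T$ if $b$ is smooth. In general we approximate $b(0)$ in $H^1$.
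Along a subsequence $q_x(\cdot,x)$ converges in $L^2_{\rm loc}$ for almost every
$x$, so the matrices $T$ converge locally uniformly. The limit is entire in
$\lambda$. It solves the first equation for all $t$ and the second for almost
all $x$. With the phases
\[
\theta_1=-z(x+2\lambda t),\qquad \theta_2=\lambda x+(2\lambda^2-1)t,\qquad
\theta_3=-\theta_1
\]
we have
\begin{gather}
\theta_2-\theta_1=\zeta x+\zeta^2t,\qquad
\theta_2-\theta_3=\zeta^{-1}x+\zeta^{-2}t,\label{phases}\\
T(\bar\lambda)^\dagger=T(\lambda)^{-1},\qquad \det T=e^{i(N-1)\theta_2}.\label{sym}
\end{gather}
For $u=Tu^0$ a direct computation gives
\begin{equation}\label{flux}
\partial_x(u^*Ju)=2\Im\lambda\,|u|^2,\qquad
\partial_t(u^*Ju)=4\Im(\lambda^2)|u|^2+4i\Im\lambda\;u^*J\mathbf qu .
\end{equation}
In every unit interval the inequality
$|\int_0^t|q_x(t',x)|dt'|\le|t|\cE(q)^{1/2}$ holds on a set of positive measure.
Gronwall's inequality therefore yields
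\begin{equation}\label{rough}
\begin{split}
\log\|(T(t,x)T(0,x)^{-1})^{\pm1}\|&\le C(1+|t|)(1+|\lambda|^2),\\
\log\|T(t,x)^{\pm1}\|&\le C\tau(1+|\lambda|^2).
\end{split}
\end{equation}

\subsection{The Weyl functions: Estimates for $s$, $\sigma$ and $\alpha$}
\label{ss:Weyl}
Let $\lambda\in\C_+$. Whenever $\lambda\in\C_+$ is the variable, $\zeta$ denotes
the preimage with $|\zeta|>1$. We recall Weyl theory for a bounded potential. By
\eqref{flux}, a solution of \eqref{Lax} is square integrable at $-\infty$
(resp.\ $+\infty$) if and only if $u^*Ju\ge0$ (resp.\ $\le0$) on $\R$. These
solutions form a line $u_\perp=su_1$ and a hyperplane $u_1=\sigma u_\perp$. The
column $s$ and the row $\sigma$ are holomorphic in $\lambda$, with
$|s|,|\sigma|<1$. Thus
\begin{equation}\label{Pi}
\Pi=g\binom1s(1,-\sigma),\qquad g=\frac1{1-\sigma s},\qquad \Re g>\frac12,
\end{equation}
and
\begin{equation}\label{Ric}
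s_x=q^*+2i\lambda s-s(qs).
\end{equation}
The sign conditions pass to limits. Hence $s,\sigma,\Pi$ converge when uniformly
bounded potentials converge locally uniformly. By transposition, $-\sigma(-x)^T$
is the function $s$ of the potential $\overline{q(-x)}$, so estimates for $s$
also hold for $\sigma$.

By \eqref{rough}, $T$ transports the line and the hyperplane. We define the zero
free holomorphic function $\alpha(t,x;\lambda)$ and the weight $W$ by
\[
T\binom1{s^0}=\alpha\binom1s,\qquad W(\lambda)=\frac{1+|\lambda|^2}{\Im\lambda}.
\]

\begin{lem}\label{lem:Weyl}
\emph{(a)} $(1-|s|^2)^{-1}+(1-|\sigma|^2)^{-1}+|g|\le CW$.

\emph{(b)} If $\Im\lambda$ is large, then $|s|+|\sigma|\le C/|\lambda|$.

\emph{(c)} $|\log|\alpha||\le C\tau(1+|\lambda|^2)$ and
$|\partial_\lambda\alpha/\alpha|\le C\tau W$. Moreover
$\tau^{-1}(\log|\alpha|+\Im\theta_1)\to0$ as $\tau\to\infty$, locally uniformly in
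$\C_+$.
\end{lem}

\begin{proof}
If $u(x)=(1,s)$, then
$1-|s|^2=2\Im\lambda\int_{-\infty}^x|u|^2\ge\Im\lambda/(|\lambda|+\|q\|_\infty)$.
This gives (a). By \eqref{Ric} the bounded function $\delta=s-iq^*/\zeta$ solves
\[
\delta_x=(2i\lambda-qs-i\zeta^{-1}q^*q)\delta
+\zeta^{-2}(|q|^2-1)q^*-i\zeta^{-1}q_x^* .
\]
For large $\Im\lambda$, Young's inequality gives
$\|\delta\|_{L^2}+\|\delta\|_{L^\infty}\le C/|\lambda|$, and (b) follows.

The first bound in (c) comes from \eqref{rough}, and the second from the
gradient estimate for harmonic functions. Next,
\[
\frac{\alpha_x}\alpha=-iz+\frac i\zeta(|q|^2-1)+q\delta,\qquad
\frac{\alpha_t}\alpha=2\lambda\frac{\alpha_x}\alpha+i(1-|q|^2+q_xs).
\]
So for fixed $\lambda$ with large imaginary part, both derivatives of
$h=\log|\alpha|+\Im\theta_1$ lie in $L_t^\infty L^2_x$. We join $(0,0)$ to $(t,x)$
through $(0,y)$ and $(t,y)$ and average over $0\le y\le\tau$. This gives
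$|h|\le C\sqrt\tau$. The harmonic functions $h/\tau$ are locally bounded in
$\C_+$, so they tend to zero in all of $\C_+$.
\end{proof}

\subsection{The continuation of $\Pi$}
Let $q\in X$. As in \cite{KL2} we compare $q$ with a function of modulus one.
Normalizing a mollification of $q$ near $\pm\infty$ and interpolating, we find a
smooth $\omega$ with $|\omega|=1$ and $q-\omega,\ \omega'\in L^2\cap C_0$. Here
$C_0$ denotes the continuous functions which vanish at infinity. Let $U(x)$ be a
unitary solution of
\[
U'=\big(\omega'^*\omega-\omega^*\omega'-(\omega\omega'^*)\omega^*\omega\big)U .
\]
Then $\omega U$ is constant, and we may assume that it is $(1,0,\dots,0)$. The
substitution $u=\diag(1,U)\tilde u$ turns \eqref{Lax} into
\begin{equation}\label{gauge}
\tilde u_x=(A_0+V)\tilde u,\qquad V\in L^2\cap C_0,\qquad V^\dagger=-V .
\end{equation}
Here $V$ does not depend on $\lambda$, and $A_0$ belongs to the potential
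$(1,0,\dots,0)$. The eigenvalues of $A_0$ are $-iz$ and $iz$, with eigenvectors
$(1,i/\zeta,0,\dots)$ and $(-i/\zeta,1,0,\dots)$, and $i\lambda$ on the last
$N-1$ coordinates. Let $\Pi^\omega(x;\zeta)$ be the spectral projection of $A_0$
for $-iz$, conjugated back by $\diag(1,U(x))$. Its $(1,1)$ entry is
$\zeta^2/(\zeta^2-1)$.

\begin{lem}\label{lem:cont}
The line $\cL(\zeta)$ and the hyperplane $\cH(\zeta)$ of Subsection \ref{ss:Weyl}
continue holomorphically to $\zeta\in\C_+$. Locally uniformly in $\zeta$, $\cL$
approaches the range of $\Pi^\omega$ as $x\to-\infty$, and $\cH$ approaches its
kernel as $x\to+\infty$. On compact subsets of $\C_+\setminus Z$,
$\|\Pi-\Pi^\omega\|$ is bounded by a function of $x$ in $L^2\cap C_0$. Along the
flow, $\Pi(t,x)=T\Pi^0T^{-1}$.
\end{lem}

\begin{proof}
For $\zeta\in\C_+$ we have $\Im z>|\Im\lambda|$. Choose, locally in $\zeta$, a
number $\mu$ with $-\Im\lambda<\mu<\Im z$. Then $A_0-\mu$ is hyperbolic with a one
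dimensional unstable space. An exponential dichotomy on a half line persists
under perturbations which vanish at infinity, and its subspaces are found by
contraction on $|x|\ge R$, see \cite{Co}. Let $\cL$ and $\cH$ consist of the
solutions for which $e^{-\mu x}u$ is bounded on $\R_-$ and on $\R_+$
respectively. They have dimensions $1$ and $N$, so they do not depend on $\mu$.
They are holomorphic and have the stated limits. For $|\zeta|>1$ we can take
$\mu=0$. By \eqref{rough} they are transported by $T$.

Locally we can write
\begin{equation}\label{a}
\Pi=\psi\chi/a,\qquad a=\chi\psi,
\end{equation}
where $\psi$ spans $\cL$, the row $\chi$ solves the adjoint equation and
annihilates $\cH$, and both are holomorphic and nowhere zero. The function $a$
does not depend on $x$. Its zeros are the poles of $\Pi$, with the same orders.

If $a\ne0$ there is a dichotomy on $\R$. Let $G$ and $G_0$ be the exponentially
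decaying kernels of $(\partial_x+\mu-A_0-V)^{-1}$ and $(\partial_x+\mu-A_0)^{-1}$.
Up to the conjugation, $G(x-0,x)=-\Pi$ and $G_0(x-0,x)=-\Pi^\omega$. The identity
$G-G_0=G_0VG$ gives $\|\Pi-\Pi^\omega\|\le Ce^{-c|\cdot|}*\|V\|$.
\end{proof}

For $\lambda\in\C_+$ the point $\hat\zeta=1/\bar\zeta$ runs through the interior
of $\Omega$, and $\lambda(\hat\zeta)=\bar\lambda$. We define
\[
\Pi_1(\lambda)=\Pi(\zeta),\qquad \Pi_3(\lambda)=\Pi(\hat\zeta)^\dagger,\qquad
\Pi_2=1-\Pi_1-\Pi_3 .
\]
By \eqref{sym}, $\Pi_j=T\Pi_j^0T^{-1}$. At spatial infinity $\Pi_3$ approaches the
spectral projection for the eigenvalue $iz$. So the solutions in its range have
size $e^{-\Im z\,x+o(|x|)}$ and lie in $\cH$. The adjoint solutions spanning its
rows have size $e^{\Im z\,x+o(|x|)}$ and annihilate $\cL$. Hence
\begin{equation}\label{orth}
\Pi_1\Pi_3=\Pi_3\Pi_1=0,
\end{equation}
and $\Pi_2$ is a projection of rank $N-1$. By Lemma \ref{lem:cont}, nonzero
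solutions in its range satisfy $|u_1|/|u|\in L^2\cap C_0$.

\subsection{The three modes: Estimates for $\Pi_j$ and $M$}
We call a family of functions on a part of $\C_+$ \emph{tame} if it is bounded by
$W^k/|f|$ for a single $k$ and a single $f\in H^\infty(\C_+)\setminus\{0\}$. Sums
and products of tame families are tame. Put
\[
\alpha_1=\alpha,\qquad \alpha_2=e^{i\theta_2},\qquad \alpha_3=1/\alpha,\qquad
M=T\sum_{j=1}^3\alpha_j^{-1}\Pi_j^0 .
\]

\begin{prop}\label{prop:key}
There is a holomorphic $S\not\equiv0$ on $\C_+$ with $|S|\le1$ such that
\begin{equation}\label{Pibound}
\|\Pi_j(t,x;\lambda)\|\le C|g|\,(1-|\sigma|^2)^{-1/2}|S|^{-1}\le CW^2/|S| .
\end{equation}
The families $M(t,x)^{\pm1}$, $(t,x)\in\R^2$, are tame.
\end{prop}

\begin{proof}
\textbf{Step 1. A monotone form.} Let $\lambda$ not be a pole of $\Pi_3$, and let
$V_j$ be the range of $\Pi^0_j$. For $u^0\in V_2\oplus V_3$ put
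$u=e^{-i\theta_2}Tu^0$ and $\cN_{t,x}(u^0)=-u^*Ju$. From $u_1=\sigma u_\perp$ and
\eqref{flux} we get
\begin{gather}
\tfrac12(1-|\sigma|^2)|u|^2\le\cN\le|u|^2,\label{N1}\\
\partial_x\cN=-4\Im\lambda\,|u_1|^2,\qquad
|\partial_t\cN|\le C\big(|\lambda|^2|u_1|^2+|\lambda||u_1||u|\big).\label{N2}
\end{gather}
On $V_2$ we have $|u_1|/|u|\in L^2$, so $\partial_x\log\cN$ is integrable. Hence
$\cN_{t,x}$ has positive definite limits $\cN_\pm$ on $V_2$ as $x\to\pm\infty$.
They do not depend on $t$, because $\partial_t\log\cN$ is bounded and tends to
zero as $|x|\to\infty$. With $\Delta=\det\cN_+/\det\cN_-\in(0,1]$ we obtain
\begin{equation}\label{N3}
\Delta\,\cN_-\le\cN_+\le\cN_{t,x}\le\cN_-\qquad\text{on }V_2 .
\end{equation}
On $V_3$ the form tends to zero as $x\to+\infty$, since $\Im z>\Im\lambda$. So for
$u^0\in V_2$ and $\tilde u^0\in V_3$,
\begin{equation}\label{N4}
\cN_{t,x}(u^0+\tilde u^0)\ge\cN_+(u^0)\ge\Delta\,\cN_{t,x}(u^0).
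\end{equation}

\noindent\textbf{Step 2. The function $S$.} At $t=0$ take a basis of solutions
adapted to $V_1,V_2,V_3$. Let $\beta(x)$ be the product of the first components
of the solutions from $V_1$ and $V_3$. By Lemma \ref{lem:cont} the determinant of
the basis has modulus
\[
(c(\lambda)+o(1))\,|\beta(x)|\,|e^{i(N-1)\theta_2}|\,(\det\cN_{0,x}|_{V_2})^{1/2}
\qquad\text{as }x\to\pm\infty,
\]
with the same $c(\lambda)>0$ at both ends. By \eqref{sym}, the functions
$S_R=\beta(-R)/\beta(R)$ satisfy
\[
|S_R|^2=(1+o(1))\frac{\det\cN_{0,R}|_{V_2}}{\det\cN_{0,-R}|_{V_2}}\le1+o(1),
\]
locally uniformly off the poles of $\Pi_3$. They are holomorphic there for large
$R$. A subsequence converges to a function $S$ with $|S|^2=\Delta$, whose
singularities are removable.

\noindent\textbf{Step 3. The bounds.} Inequality \eqref{Pibound} follows from
\eqref{Pi}, \eqref{N1} and \eqref{N4}. The matrix $M$ maps $V_j$ onto the range of
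$\Pi_j$. It sends $(1,s^0)$ to $(1,s)$. By \eqref{N1} and \eqref{N3} its
restriction to $V_2$ is tame, with tame inverse. Since the $\Pi_j$ are tame, the
determinant of an adapted basis is comparable, up to tame factors, to the
product of the volumes of its three blocks. As $\det M=1$, the restriction to
$V_3$ is also tame, with tame inverse.
\end{proof}

We record two consequences. First, $\log\|\Pi(t,x;\zeta)\|$ is subharmonic in
$\C_+\setminus Z$, and \eqref{Pibound} gives it a locally integrable majorant,
also across the unit circle. Therefore
\begin{equation}\label{locbd}
\Pi(t,x;\cdot)\text{ is locally bounded in }\C_+\setminus Z,
\text{ uniformly in }(t,x).
\end{equation}
Second, $S$ vanishes at the poles of $\Pi_3$. The Blaschke condition for $S$ gives
$\sum_{\zeta\in Z}(1-|\zeta|^2)\Im\zeta<\infty$. The set $Z_v$ can accumulate only
at $-v/2\in(-1,1)$, so $\sum_{\zeta\in Z_v}\Im\zeta<\infty$.

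\subsection{Real spectral parameters: Estimates for $T$}

\begin{lem}\label{lem:real}
There is a function $c\ge1$ on $\R\setminus[-1,1]$, with $\log c$ locally
integrable, such that for all $(t,x)$
\[
\|T(t,x;\lambda)^{\pm1}\|\le c(\lambda)\,|g(t,x;\lambda+i0)|^{1/2}
\quad\text{for a.e. }\lambda\in\R\setminus[-1,1].
\]
Moreover $\log(1-|\sigma^0|^2)$ is locally integrable there.
\end{lem}

\begin{proof}
Let $D$ be a disc with real center and $\bar D\cap[-1,1]=\emptyset$. Let
$\lambda\in D$ with $\eta=\Im\lambda>0$. We multiply the two eigenvectors listed
after \eqref{gauge} by $(1-\zeta^{-2})^{-1/2}$. This gives an eigenbasis of $A_0$
which is holomorphic near $\bar D$ and $J$-orthonormal for real $\lambda$. In
this basis $V$ becomes a matrix $\tilde V$ with
$\|\tilde V+\tilde V^\dagger\|\le C\eta\|V\|$. After division by a scalar
function, \eqref{gauge} at $t=0$ reads
\[
y_x=\big(\diag(0,2iz,i\zeta,\dots,i\zeta)+\tilde V-\tilde V_{11}\big)y .
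\]
For the solution in $\cL$ we have $y_\perp/y_1\in L^2\cap C_0$ near $-\infty$. So
$\partial_x\log y_1$ is integrable there, and we can normalize $y_1(-\infty)=1$,
holomorphically in $\lambda$. Let $\Phi=y^*Jy$, so that
$|y|^2=\Phi+2|y_\perp|^2$. As long as $\Phi>0$,
\[
\Phi_x\ge2\eta|y_\perp|^2-C\eta\|V\|\,|y|\,|y_\perp|\ge-C\eta\|V\|^2\Phi
\qquad\text{for }x\le-R.
\]
Here $R$ is chosen, independently of $\lambda$, so that $\|V\|$ is small. Hence
$\Phi(-R)\ge c_0>0$ in $D\cap\C_+$. At $x=-R$ the function $1/y_1$ is thus bounded
and holomorphic, and $1-|y_\perp/y_1|^2\ge c_0|y_1|^{-2}$. The boundary values of
the left hand side therefore have a locally integrable logarithm. For real
$\lambda$ the changes of basis and the passage from $-R$ to $0$ are bounded and
$J$-unitary. So $\log(1-|s^0|^2)$ is locally integrable, and likewise
$\log(1-|\sigma^0|^2)$.

For a.e.\ $\lambda\in\R\setminus[-1,1]$ the $J$-unitary matrix $T$ maps the lines
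through $(1,s^0)$ and $(1,\sigma^{0*})$ to those through $(1,s)$ and
$(1,\sigma^*)$. Hence $\kappa=(1-|s|^2)(1-|\sigma|^2)|g|^2$ does not depend on
$(t,x)$, and $\log\kappa$ is locally integrable. Since $1-|\sigma|^2\le2/|g|$, we
get $(1-|s|^2)^{-1}\le2|g|/\kappa$. Finally $T$ is a product of a unitary matrix
and two hyperbolic rotations, which move $s^0$ to $0$ and $0$ to $s$. This gives
$\|T^{\pm1}\|\le4(1-|s^0|^2)^{-1/2}(1-|s|^2)^{-1/2}$.
\end{proof}

\section{The local limits}\label{sec:limit}
In this section we prove Theorem \ref{thm:limit}. A subscript $n$ denotes
evaluation at $(t_n,x_n)$, and a prime denotes $\partial_\lambda$. We pass to
subsequences freely and assume that $(t_n,x_n)/\tau_n\to(t_*,x_*)\ne(0,0)$. Put
$\vartheta_j=\theta_j(t_*,x_*;\cdot)$. Then
\[
Z_v=\{\zeta\in Z:\ x_*+2t_*\Re\zeta=0\}.
\]
It suffices to study $\Pi^p$ at $x=0$, since $x_n$ may be replaced by $x_n+x$. By
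Subsection \ref{ss:Weyl}, \eqref{locbd} and Vitali's theorem, $\Pi_n\to\Pi^p$
locally uniformly in $\C_+\setminus Z$.

\subsection{The limit is reflectionless}
Let $D$ be a disc with real center and $\bar D\cap[-1,1]=\emptyset$. We write
$D^+=D\cap\C_+$ and $I=D\cap\R$. The notation $G_n\rightharpoonup G$ means that
$hG_n\to hG$ weakly in $L^1(I)$ for some weight $h$ which is positive a.e. Such
limits are unique. They commute with $\dagger$ and with multiplication by fixed
measurable matrices.

\begin{lem}\label{lem:Hardy}
Let $G_n$ be a tame sequence of holomorphic matrix functions in $D^+$, each of
them bounded, which converges to $G$ off a discrete set. Suppose that
$\|G_n\|\le c|g_n|^\gamma$ a.e.\ on $I$, where $\gamma>0$ and $\log c\in L^1(I)$.
Then $G$ is in the Smirnov class of $D^+$. If $\gamma=\frac12$, then
$G_n\rightharpoonup G$.
\end{lem}

\begin{proof}
Each $g_n^{-\gamma}G_n$ is bounded. The boundary values have a common majorant
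whose logarithm is integrable for harmonic measure on $\partial D^+$. So there is
a bounded outer function $o$ with $\|oG_n\|\le|g_n|^\gamma$ in $D^+$ for all $n$.
The functions $g_n$ and their limit have positive real part. They are therefore
outer and bounded in $H^{3/4}$. This proves the first claim. If $\gamma=\frac12$,
then $oG_n$ is bounded in $H^{3/2}$, and its boundary values converge weakly to
those of $oG$.
\end{proof}

We call $\lambda_0\in\R\setminus[-1,1]$ \emph{regular} if the three numbers
$\vartheta_j'(\lambda_0)$ are distinct. By \eqref{phases} all but finitely many
points are regular.

\begin{prop}\label{prop:refl}
Let $D$ be a small disc around a regular point. Then $\Pi_3^p$ is in the Smirnov
class of $D^+$, and $\Pi_j^p=(\Pi^p_j)^\dagger$ a.e.\ on $I$ for $j=1,2,3$.
\end{prop}

\begin{proof}
\textbf{Step 1. Unimodular multipliers.} Let $O_n$ be the outer function in
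$\C_+$ with modulus $|\alpha_n|$ on $I$ and $1$ on $\R\setminus I$. We have
$|\alpha_n|^{\pm1}\le\sqrt2\|T_n^{\pm1}\|$, and $2g_n$ is outer with modulus at
least $1$. So the $O_n^{\pm1}$ are tame by Lemmas \ref{lem:real} and
\ref{lem:Weyl}(a). Put
\[
e_1=\alpha_n/O_n,\qquad e_2=e^{i\theta_2(t_n,x_n)},\qquad e_3=1/e_1 .
\]
The harmonic functions $\tau_n^{-1}\log|e_j|$ are uniformly bounded in $D^+$ and
vanish on $I$. They extend to $D$ as odd functions. By Lemma \ref{lem:Weyl}(c)
they converge to $-\Im\vartheta_j$ in $C^1_{\rm loc}(D)$. Order the indices so
that $\vartheta'_{j_1}<\vartheta'_{j_2}<\vartheta'_{j_3}$ at the center. We shrink
$D$, keeping the $e_j$. For large $n$ the quotients $e_{j_2}/e_{j_1}$ and
$e_{j_3}/e_{j_2}$ are then bounded by $1$ in $D^+$, and they tend to zero there.

By Proposition \ref{prop:key} the matrices
\[
L_{j,n}=e_j^{-1}T_n\Pi_j^0,\qquad R_{j,n}=e_j\Pi_j^0T_n^{-1}
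\]
are tame. We may assume that they converge off a discrete set to meromorphic
functions $L_j,R_j$. Then
\begin{equation}\label{LR}
L_jR_j=\Pi_j^p,\qquad L_j=\Pi^p_jL_j,\qquad R_j=R_j\Pi_j^p .
\end{equation}
By the ordering, $e_{j_1}^{-1}T_n=\sum_j(e_j/e_{j_1})L_{j,n}$ is tame and tends to
$L_{j_1}$. In the same way $e_{j_3}T_n^{-1}$ is tame and tends to $R_{j_3}$.

\noindent\textbf{Step 2. Weak limits.} The function
$-\log(1-|\sigma^0|^2)=\sum_k|\sigma^0|^{2k}/k$ is a sum of bounded subharmonic
functions. Its boundary values on $\partial D^+$ are integrable by Lemmas
\ref{lem:Weyl} and \ref{lem:real}, so it has a harmonic majorant. By
\eqref{Pibound} there is a nonzero $f\in H^\infty(D^+)$ such that all $f\Pi_j^0$
are bounded. Lemma \ref{lem:Hardy} with $\gamma=\frac12$ now applies to
$fL_{j,n}$, $fR_{j,n}$, $e_{j_1}^{-1}T_n$ and $e_{j_3}T_n^{-1}$.

On $I$ we have $T_n^{-1}=T_n^\dagger$ and $|e_j|=1$. Hence
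\[
R_{j_1,n}=\Pi_{j_1}^0(e_{j_1}^{-1}T_n)^\dagger,\qquad
L_{j_3,n}=(e_{j_3}T_n^{-1})^\dagger\Pi_{j_3}^0 .
\]
In the weak limit $R_{j_1}=\Pi_{j_1}^0L_{j_1}^\dagger$ and
$L_{j_3}=R_{j_3}^\dagger\Pi^0_{j_3}$. By \eqref{LR} this gives
$R_{j_1}=R_{j_1}(\Pi^p_{j_1})^\dagger$ and $L_{j_3}=(\Pi^p_{j_3})^\dagger L_{j_3}$,
and then
\[
\Pi_{j_1}^p=\Pi_{j_1}^p(\Pi^p_{j_1})^\dagger,\qquad
\Pi^p_{j_3}=(\Pi^p_{j_3})^\dagger\Pi_{j_3}^p .
\]
The right hand sides are invariant under $\dagger$. So two of the projections are
invariant, and hence also the third.

\noindent\textbf{Step 3. The Smirnov property.} Suppose that $|e_3/e_2|\le1$. The
range of $\Pi_3^0$ is spanned by a bounded holomorphic column $\psi$ whose entries
$\psi_m$ have no common inner factor. Let $\be_m$ be a coordinate vector. The
matrix $Y=\psi\,\be_m^T(1-\Pi_1^0)/g^0$ is bounded and holomorphic, and
\begin{equation}\label{conj}
g^0\,T_nYT_n^{-1}=\psi_m\Pi_{3,n}+\frac{e_3}{e_2}\,L_{3,n}\psi\,\be_m^TR_{2,n}.
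\end{equation}
The right hand side is tame and tends to $\psi_m\Pi_3^p$. By Lemma
\ref{lem:Hardy} with $\gamma=1$, applied to $T_nYT_n^{-1}$, this limit is in the
Smirnov class. The inner denominator of $\Pi_3^p$ thus divides every $\psi_m$, so
it is trivial. If $|e_2/e_3|\le1$ we argue in the same way with
$Y=(1-\Pi_1^0)\be_m\chi/g^0$, where $\chi$ spans the rows of $\Pi_3^0$.
\end{proof}

\subsection{The velocities of the poles}

\begin{lem}\label{lem:vel}
The function $\Pi^p$ is holomorphic at every $\zeta_1=\xi+i\nu\in Z\setminus Z_v$.
Its poles on the unit circle are simple.
\end{lem}

\begin{proof}
Put $\gamma=\nu(x_*+2\xi t_*)\ne0$. Suppose first that $|\zeta_1|<1$, and let
$\lambda_1\in\C_+$ be the point with $\hat\zeta=\zeta_1$. By Lemma
\ref{lem:Weyl}(c) and \eqref{phases},
$\tau_n^{-1}\log|\alpha_{3,n}/\alpha_{2,n}|$ converges near $\lambda_1$ to a
function with value $-\gamma$ at $\lambda_1$. If $\gamma>0$ we use \eqref{conj}
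near $\lambda_1$, with $e_j=\alpha_{j,n}$ and a holomorphic $\psi$ with
$\psi_m=1$. The left hand side is holomorphic, and the right hand side tends to
$\Pi_3^p$ uniformly on a small circle. So $\Pi_3^p$ has no pole inside. If
$\gamma<0$ we use the other choice of $Y$.

Now let $|\zeta_1|=1$. Here $\lambda$ is a local coordinate, with
$\lambda(\zeta_1)=\xi$. We have $\Pi=\Pi_1(\lambda)$ for $\Im\lambda>0$ and
$\Pi=\Pi_3(\bar\lambda)^\dagger$ for $\Im\lambda<0$. Since $\|\Pi_1\|\le CW$, poles
on the unit circle are simple. At a pole $\sigma s\to1$ and
$|s|,|\sigma|\le1$, so $\sigma-s^*\to0$. By \eqref{Pi} the residue of $\Pi^0$ has
the form $c\,\psi\psi^*J$. That of $\Pi_n$ is then $c\,(T_n\psi)(T_n\psi)^*J$.

By Proposition \ref{prop:key} and \eqref{sym}, the norms of $T_n\Pi^0$ at
$\lambda\in\C_+$ and at $\bar\lambda$ are bounded by $|\alpha_n(\lambda)|$ times a
tame factor. The same holds for $\Pi^0T_n^{-1}$ with $|\alpha_n(\lambda)|^{-1}$. We
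apply the sub-mean value inequality on small discs to
$\log\|(\lambda-\xi)T_n\Pi^0\|$ and $\log\|(\lambda-\xi)\Pi^0T_n^{-1}\|$. At the
center both equal $\log|T_n\psi|$ up to a constant. Since
$-\Im\vartheta_1(\xi)=\gamma$, Lemma \ref{lem:Weyl}(c) and dominated convergence
give $\limsup\tau_n^{-1}\log|T_n\psi|\le-|\gamma|$. The residues tend to zero.
\end{proof}

\subsection{Differentiation in the spectral parameter}
Fix $\lambda_0\in\R\cup\{\infty\}$. Let $w=-1/(\lambda-\lambda_0)$, or $w=\lambda$
if $\lambda_0=\infty$. In the half planes $\Im w>h>0$ we have $W\le C_h|w|^2$. A
function has \emph{bounded type} if it is a quotient of two bounded holomorphic
functions in such a half plane. We use the following classical facts, see
\cite{Le}. If $f\not\equiv0$ has bounded type, then the \emph{mean type}
\[
\ft(f)=\lim_{y\to\infty}y^{-1}\log|f|_{w=iy}
\]
exists and is finite, provided $y$ avoids a set of finite logarithmic measure. If
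$f$ is also holomorphic, then
\begin{equation}\label{cone}
\log|f|\le\ft(f)\Im w+o(|w|)\qquad\text{in each cone }|\Re w|\le C\Im w .
\end{equation}
If $|f|\le1$ for $\Im w>h$, then
\begin{equation}\label{PL}
|f|\le e^{\ft(f)(\Im w-h)}\qquad\text{for }\Im w>h.
\end{equation}
We put $\ft(0)=-\infty$, and for matrices we take the maximum over the entries.
By \eqref{PL} we can write $f=e^{-i\ft(f)w}f_1/f_2$ with bounded $f_1,f_2$ of mean
type zero. Cauchy's estimate then shows that $f'$ has bounded type in every
smaller half plane, and that $\ft(f'/f)\le0$.

\begin{prop}\label{prop:deriv}
The poles of $\Pi_3^p$ in $\C_+$ are simple, and $\ft(\Pi^p_3)\le0$ at every
$\lambda_0\in\R\cup\{\infty\}$.
\end{prop}

\begin{proof}
\textbf{Step 1. An identity.} Write $\Pi_3^0=\psi\chi/a$ with $a=\chi\psi$. Here
the meromorphic column $\psi$ and row $\chi$ are normalized by $\psi_m=\chi_l=1$,
for indices to be chosen. Define
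\[
K=\Big(\psi'-\frac{a'}a\psi\Big)\be_m^T-\be_l\chi'+(\chi'\psi)\,\be_l\be_m^T .
\]
Then $K\psi=\psi'-(a'/a)\psi$ and $\chi K=-\chi'$, so that
$(\Pi_3^0)'=[K,\Pi_3^0]$. Put
\[
\rho_n=\alpha_{3,n}/\alpha_{2,n},\qquad E_n=1+(\rho_n-1)\Pi_3^0,
\]
\[
\tilde T_n=M_nE_n=T_n\big(\alpha_{1,n}^{-1}\Pi_1^0+\alpha_{2,n}^{-1}(1-\Pi_1^0)\big).
\]
The last expression shows that $\tilde T_n^{\pm1}$ is holomorphic in $\C_+$. From
$E_n'=\rho_n'\Pi_3^0+[K,E_n]$ we obtain
\begin{equation}\label{Kn}
K_n:=(\tilde T_n'+\tilde T_nK)\tilde T_n^{-1}
=\frac{\rho_n'}{\rho_n}\,\Pi_{3,n}+(M_n'+M_nK)M_n^{-1}.
\end{equation}
The last term is locally bounded off a discrete set, uniformly in $n$. By Lemma
\ref{lem:Weyl}(c) and \eqref{phases},
\begin{equation}\label{Klim}
\tau_n^{-1}K_n\to\varphi\,\Pi_3^p,\qquad
\varphi=i(\vartheta_3-\vartheta_2)'=\frac{i(x_*\zeta+2t_*)}{z\zeta^2},
\end{equation}
locally uniformly off that set. The function $\varphi$ has no zeros in $\C_+$, and
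$\ft(\varphi)=0$.

\noindent\textbf{Step 2. Interior points.} Near a given point of $\C_+$ choose
$m,l$ so that $\psi$ and $\chi$ are holomorphic. Then $K$ has at most a simple
pole there. So has $K_n$, by its definition, and so has the limit in
\eqref{Klim}.

\noindent\textbf{Step 3. Boundary points.} By \eqref{Pibound}, $\Pi_3^0$ has
bounded type in $\Im w>1$. Let $(m,l)$ be the position of an entry of largest
mean type. Then $\ft(\psi)\le0$ and $\ft(\chi)\le0$, and hence $\ft(K)\le0$.

We have $|\rho_n'/\rho_n|\le C\tau_nW$, and $\Pi_{3,n}$, $M_n^{\pm1}$ are tame. By
the right hand side of \eqref{Kn} and Cauchy's estimate, there is a bounded
holomorphic $f\not\equiv0$ in $\Im w>2$, independent of $n$, with
$\|fK_n\|\le\tau_n$ there.

We claim that for fixed $n$ the matrices $\tilde T_n^{\pm1}$ grow at most
polynomially in $w$ when $\Im w$ is large. For finite $\lambda_0$ this follows from
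\eqref{rough} and Lemma \ref{lem:Weyl}. Let $\lambda_0=\infty$. The matrix
$\tilde T_n$ sends $(1,s^0)$ to $(1,s_n)$, and it equals $e^{-i\theta_2}T_n$ on
$V_2\oplus V_3$. There $|u_1|\le C|u|/|\lambda|$ by Lemma \ref{lem:Weyl}(b). So both
derivatives of $\log\cN$ are bounded, by \eqref{N1} and \eqref{N2}. This proves the
claim.

The definition of $K_n$ now gives $\ft(K_n)\le0$. By \eqref{PL},
\[
\tau_n^{-1}\|fK_n\|\le Ce^{\ft(f)(\Im w-2)}\qquad\text{for }\Im w>2,
\]
and this bound is uniform in $n$. In the limit
$\ft(f\varphi\Pi_3^p)\le\ft(f)$, that is, $\ft(\Pi_3^p)\le0$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:limit}}\label{ss:concl}
Let $F$ be given by \eqref{F} with $\Pi=\Pi^p$ and $\Lambda=Z_v$. By Lemma
\ref{lem:vel} and Proposition \ref{prop:deriv} it is holomorphic in $\C_+$. We have
to show that it is bounded. Below, $s$ and $\sigma$ belong to $p$.

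\smallskip\noindent\textbf{Step 1. The real axis.} By Proposition \ref{prop:refl},
$s=\sigma^*$ a.e.\ on $\R\setminus[-1,1]$. So $s(\bar\zeta)=\sigma(\zeta)^*$
continues $s$ to a holomorphic function on $|\zeta|>1$ with $|s|\le1$. It vanishes
at infinity by Lemma \ref{lem:Weyl}(b). The Schwarz lemma gives
\begin{equation}\label{Schwarz}
|s(\zeta)|\le\frac1{|\zeta|},\qquad
\|\Pi^p(\zeta)\|\le\frac{|\zeta|^2+1}{|\zeta|^2-1}\qquad\text{for }|\zeta|>1.
\end{equation}
For a.e.\ $\zeta\in(-1,1)$ Proposition \ref{prop:refl} shows that
$\Pi^p=\psi\psi^*J/(\psi^*J\psi)$ for some $\psi$. By \eqref{orth},
$\psi_1=s(1/\zeta)^*\psi_\perp$, and so $\|\Pi^p\|\le(1+\zeta^2)/(1-\zeta^2)$.
Altogether $\|F\|\le1$ a.e.\ on $\R$. By \eqref{Schwarz} and the Smirnov property,
$F$ is bounded near infinity and near every real point, with the possible
exception of finitely many $\zeta_0\in[-1,1]$.

\smallskip\noindent\textbf{Step 2. The exceptional points.} Fix such a $\zeta_0$.
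Let $k=1$ if $|\zeta_0|<1$ and $k=2$ if $\zeta_0=\pm1$. The function
$\log^+\|F\|$, extended by zero to the lower half plane, is subharmonic in a
punctured neighbourhood of $\zeta_0$.

For $\zeta$ inside $\Omega$ we have $\Pi^p(\zeta)=\Pi^p_3(\bar\lambda)^\dagger$. The
coordinate $w$ of $\bar\lambda$ at $\lambda_0=\lambda(\zeta_0)$ satisfies
$|w|\asymp|\zeta-\zeta_0|^{-k}$. By the canonical factorization, the mean of
$\log(1/|S|)$ over $\{w\in\C_+:|w|<R\}$ is $O(R)$. We apply the sub-mean value
inequality on the disc of radius $|\zeta-\zeta_0|/2$ around $\zeta$. With
\eqref{Pibound} and \eqref{Schwarz} this gives
\[
\log^+\|F(\zeta)\|\le C|\zeta-\zeta_0|^{-k}.
\]
Let $\Sigma=\C_+$ if $k=1$, and $\Sigma=\{\zeta\in\C_+:\pm\Re\zeta<1\}$ if
$\zeta_0=\pm1$. This is a sector of opening $\pi/k$ with vertex $\zeta_0$. Near
$\zeta_0$ its bisector is mapped into a cone as in \eqref{cone}. So Proposition
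\ref{prop:deriv} gives $\log^+\|F\|=o(|\zeta-\zeta_0|^{-k})$ on the bisector. By the
Phragm\'en-Lindel\"of theorem, a function with these two growth bounds which is
bounded on the sides of $\Sigma$ is bounded in $\Sigma$ near $\zeta_0$.

If $k=1$ this shows that $F$ is bounded near $\zeta_0$. If $k=2$, then
$|\zeta|^2-1\ge|\zeta-\zeta_0|^2$ in $\C_+\setminus\Sigma$. So $(\zeta-\zeta_0)F$ is
bounded there near $\zeta_0$ by \eqref{Schwarz}, and therefore also in $\Sigma$.
Since $\|F\|\le1$ on $\R$, a second application of the theorem shows that $F$ is
bounded near $\zeta_0$.

\smallskip
This proves \eqref{F}. Now $\Pi^p$ is bounded near all real points other than
$\pm1$ and the accumulation point of $Z_v$, and $\Pi^p=(\Pi^p)^\dagger$ a.e.\ on
$\R$. So it continues by reflection, with at most simple poles at $\pm1$. The
second identity in \eqref{refl} is \eqref{orth}. Hence $p\in\cR(Z_v)$. \qed

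\section{Multi-solitons and the resolution}\label{sec:res}

\subsection{Proof of Theorem \ref{thm:R}}
The removal of solitons in Step 3 is the classical dressing transformation; see
\cite{KT} for its use in stability theory.

\smallskip\noindent\textbf{Step 1. Compactness.} Let $p\in\cR(\Lambda)$. By
\eqref{refl}, $s(\bar\zeta)=\sigma(\zeta)^*$. So $s=\sum_{k\ge0}s_k\zeta^{-k}$ is
holomorphic and bounded by $1$ in $|\zeta|>1$. Comparing coefficients in the
integrated form of \eqref{Ric} gives $s_0=0$, $s_1=ip^*$ and $s_2=p_x^*$. Hence
$|p|\le1$, $|p_x|\le1$, and \eqref{Schwarz} holds. As in Subsection \ref{ss:concl},
$\|F\|\le1$ on $\R$, and so in $\C_+$.

Consequently, if $\Lambda_n$ decreases to $\Lambda_\infty$, every sequence
$p_n\in\cR(\Lambda_n)$ has a subsequence which converges locally uniformly to an
element of $\cR(\Lambda_\infty)$. Note also that points of $\Lambda$ which are not
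poles can be deleted, since their Blaschke factors divide $F$.

\smallskip\noindent\textbf{Step 2. At most one pole.} If $\Lambda$ is finite, the
range of $\Pi$ is spanned by a polynomial vector $\psi(x;\zeta)$ without zeros. We
can take $\psi_1$ monic, and then $\deg\psi_\perp<\deg\psi_1$. With
$\psi^\sharp(\zeta)=\psi(\bar\zeta)^*$, the identities \eqref{refl} become
\[
\Pi=\frac{\psi\psi^\sharp J}{\psi^\sharp J\psi},\qquad
\psi^\sharp(1/\zeta)J\psi(\zeta)=0 .
\]
The second shows that $\psi_1(0)=0$, and that $\psi^\sharp J\psi$ vanishes at
$\pm1$. The zeros of $\psi^\sharp J\psi$ are the poles of $\Pi$, which are simple.
Hence
\begin{equation}\label{den}
\psi^\sharp J\psi=(\zeta^2-1)\prod_j(\zeta-\zeta_j)(\zeta-\bar\zeta_j),
\end{equation}
where the $\zeta_j$ are the poles in $\C_+$.

If there is no pole, then $\psi=(\zeta,ip^*)$. So $|p|=1$ and $p_x^*=s_2=0$.
Conversely let $\Lambda$ be arbitrary and $|p(x)|=1$ at some point. The equality
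case of the Schwarz lemma gives $s=ip^*/\zeta$ there, so there is no pole in
$\C_+$. This proves (1).

Suppose that $\zeta_1=\xi+i\nu$ is the only pole. Then
$\psi=(\zeta(\zeta-\mu),\,ip^*\zeta+c)$ with $c\ne0$. The pair $(\mu,c)$ is the
unique solution of the linear equations $\psi_1s=\psi_\perp$, so it is $C^1$ in
$x$. Comparing coefficients in \eqref{den} we get
\[
\mu=\xi+i\eta\ \text{ with }\eta\text{ real},\qquad
1-|p|^2=\nu^2-\eta^2,\qquad |c|=|\zeta_1| .
\]
The line through $\psi$ is transported by \eqref{Lax}. So $\psi_x-A\psi=h\psi$,
where $h$ is a Laurent polynomial in $\zeta$. The first component gives
$h=\frac i2\zeta+O(1/\zeta)$ at infinity, and the others give
$h=-\frac i{2\zeta}+O(1)$ at zero. Thus $h=iz$, which means
\[
\mu_x=i(1-|p|^2),\qquad pc=-i\mu,\qquad c_x=0,\qquad p^*_x=c+i\mu p^* .
\]
So $\eta_x=\nu^2-\eta^2>0$ and $\eta=\nu\tanh(\nu(x-x_0))$. The component of $p$ in
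the direction $c^*$ is $(\eta-i\xi)/|\zeta_1|$. The orthogonal part is a constant
vector times $e^{-i\xi x}\sech(\nu(x-x_0))$. Its length is fixed by
$1-|p|^2=\nu^2-\eta^2$, and we arrive at \eqref{soliton}. This proves (2).

\smallskip\noindent\textbf{Step 3. Removal of a pole.} Let $\zeta_1=\xi+i\nu$ be a
pole with $|\zeta_1|<1$, and $\lambda_1=\lambda(\zeta_1)$. Write $\Pi=\psi\chi/a$
near $\zeta_1$ as in \eqref{a}, and let $\phi=\psi(\cdot;\zeta_1)$. By \eqref{refl}
and \eqref{Schwarz}, $\phi_1=s(\hat\zeta_1)^*\phi_\perp$ and
$|\phi_1|\le|\zeta_1||\phi_\perp|$. Define
\begin{equation}\label{Darboux}
E=\frac{\phi\phi^*J}{\phi^*J\phi},\qquad
G=1-E+\frac{\lambda-\lambda_1}{\lambda-\bar\lambda_1}E,\qquad
\tilde p=p-4\Im\lambda_1\frac{\phi_1\phi_\perp^*}{\phi^*J\phi}.
\end{equation}
We have $E_x=(1-E)A(\lambda_1)E-EA(\bar\lambda_1)(1-E)$. So $(G_x+GA)G^{-1}$ has no
finite poles in $\lambda$. Expanding at infinity we see that it is the Lax matrix
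of $\tilde p$. Since $G^{\pm1}$ is bounded in $x$, we get
$\Pi^{\tilde p}=G\Pi^pG^{-1}$.

This function satisfies \eqref{refl}, because
$G(\bar\lambda)^\dagger=G(\lambda)^{-1}$. It has no pole at $\hat\zeta_1$, by Weyl
theory. It has none at $\zeta_1$, because $a$ has a simple zero there, $G\psi$
vanishes there, and $\chi G^{-1}$ is holomorphic in view of $\chi(\zeta_1)\phi=0$.
Away from these two points $G^{\pm1}$ is bounded in $\C_+$. Hence
$\tilde p\in\cR(\Lambda\setminus\{\zeta_1\})$. At most one point of $\Lambda$ lies
on the unit circle, so (3) follows.

\smallskip\noindent\textbf{Step 4. Infinitely many poles.} We claim that
$d(p,\tilde p)\le C(\xi)\nu$. Since $\Im\lambda_1=-\frac\nu2(|\zeta_1|^{-2}-1)$, we
have $|\tilde p-p|\le2\nu/|\zeta_1|$. This suffices unless $\xi=0$ and
$\nu\le\frac12$. In that case $s(\hat\zeta_1)=\nu p^*+O(\nu^2)$, and so
\[
\tilde p=p\,(1-2P)+O(\nu),\qquad P=\phi_\perp\phi_\perp^*/|\phi_\perp|^2 .
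\]
The matrix $1-2P$ is unitary, and $P_x=O(\nu)$ because
$\partial_x\phi_\perp=i\lambda_1\phi_\perp+p^*\phi_1$. This proves the claim.

For large $m$ we remove $\zeta_{m+1},\dots,\zeta_n$ one after the other and let
$n\to\infty$. By Step 1 we obtain $p_m\in\cR(\{\zeta_1,\dots,\zeta_m\})$ with
$d(p,p_m)\le C\sum_{j>m}\Im\zeta_j$. This proves (4). \qed

\subsection{Proof of Theorem \ref{thm:main}}
A \emph{profile} is a locally uniform limit of $q(t_n,y_n+\cdot)$ along a
subsequence.

\smallskip\noindent\textbf{Step 1. Selection of the profiles.} Suppose that
$x_n^1,\dots,x_n^m$ and a subsequence have been chosen. Let $\varepsilon_m$ be the
supremum of the energies of the profiles with $|y_n-x_n^j|\to\infty$ for all
$j\le m$. If $\varepsilon_m=0$ we stop. Otherwise we choose such a profile
$p^{m+1}$ with energy at least $\varepsilon_m/2$, and a subsequence along which
$x^{m+1}_n/t_n$ has a limit $v_{m+1}$. By lower semicontinuity
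$\sum_j\cE(p^j)\le\cE(q)$, so $\varepsilon_m\to0$. We take the diagonal
subsequence. Theorems \ref{thm:limit} and \ref{thm:R} give $p^j\in\cR(Z_{v_j})$ and
$|v_j|<2$. So (1) holds.

A profile of small energy is close to a constant of modulus one on $[-1,1]$.
Choose $m$ with $\varepsilon_m$ small. If the first assertion in (2) failed for
every $R$, we would find a profile which contradicts the definition of
$\varepsilon_m$. The second assertion follows from the first and (1).

\smallskip\noindent\textbf{Step 2. Counting.} Let $\zeta_1\in Z$ have multiplicity
$k$. Let $\Gamma$ bound a closed disc in $\C_+$ around $\zeta_1$ which contains no
other point of $Z$. Let $f$ be $q(t_n)$ or a profile, and write
$\Pi^f=\psi\chi/a$ near the disc as in \eqref{a}. Call $x$ \emph{good} if the entry
$\Pi^f_{11}(x;\cdot)=\psi_1\chi_1/a$ has no zero on $\Gamma$. For good $x$ let
$\iota_f(x)$ be the number of zeros of $\psi_1(x;\cdot)$ in the disc. It is
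constant on intervals of good points.

By Lemma \ref{lem:cont} all $x$ of large modulus are good, and
$\iota_f(-\infty)=0$. For large positive $x$, $\chi_1$ has no zero in the disc, and
$\Pi^f_{11}$ is close to $\zeta^2/(\zeta^2-1)$ on $\Gamma$. By the argument
principle, $\iota_f(+\infty)$ is the multiplicity of $\zeta_1$ for $f$. For a
profile this is $0$ or $1$, by Theorem \ref{thm:limit}.

The bound \eqref{locbd} holds uniformly for all profiles. By Vitali's theorem and
compactness, every point is good for a profile of sufficiently small energy. As
in Step 1 there are therefore $m,R$ such that, for large $n$, all $y$ with
$|y-x_n^j|\ge R$ for $j\le m$ are good for $q(t_n)$. Also $\zeta_1$ is not an
eigenvalue of $p^j$ for $j>m$. We enlarge $R$ so that all $|x|\ge R$ are good for
$p^1,\dots,p^m$. Then
\[
k=\sum_{j\le m}\big(\iota_{q(t_n)}(x_n^j+R)-\iota_{q(t_n)}(x_n^j-R)\big).
\]
The $j$-th term is the winding number of $\psi_1(x_n^j+R)/\psi_1(x_n^j-R)$ along
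$\Gamma$. This quotient is determined by $\Pi$ at the left endpoint and by the
potential on the interval. So it converges uniformly on $\Gamma$ to the
corresponding quotient for $p^j$. For large $n$ the $j$-th term therefore equals
$\iota_{p^j}(+\infty)$. This proves (3). \qed

\end{document}
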